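\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conventions}{Standing conventions}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\Ann}{\mathbb A}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\artanh}{artanh}

\title[Local equations and Holley's theorem]{Local equations and the failure of Holley's theorem on a hyperbolic group}
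\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider shift-invariant stationary measures of Glauber dynamics for finite-range spin systems on a countable group. On $\Z^d$, a theorem of Holley asserts that all of them are Gibbs measures, and analogous results hold on amenable groups and free groups. We show that the theorem fails in general: a word-hyperbolic group carries a shift-invariant, finite-range interaction whose Glauber dynamics has a shift-invariant stationary measure that is not Gibbs. The same happens on every group over which some uniform Bernoulli shift has a generator of smaller entropy than its base. Consequently, Holley's theorem on a group implies Gottschalk's surjunctivity conjecture for that group. The proof reduces the infinite system to a closed ``local equation,'' in the spirit of Lacker and Zhang, which describes an engine running forever on a single heat bath.
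\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the stationary measures of Glauber dynamics on a countable group $\Gamma$, with identity $o$. Let $\A$ be a finite alphabet. The group acts on $\A^\Gamma$ by the shifts $(g^{-1}\sigma)_h=\sigma_{gh}$, and we write $f_g(\sigma):=f(g^{-1}\sigma)$ for the translates of a function $f$. A function is \emph{local} if it depends on finitely many coordinates. An \emph{interaction} is a local function $\Phi:\A^\Gamma\to\R$, and its formal Hamiltonian is $H=\sum_g\Phi_g$. Let $\sigma^{g,b}$ denote $\sigma$ with the spin at $g$ replaced by $b$. The \emph{Glauber dynamics} is the Markov process with generator
\begin{equation}\label{eq:glauber}
\mathcal Lf(\sigma)=\sum_{g\in\Gamma}\sum_{b\in\A}\gamma_g(b\,|\,\sigma)\big(f(\sigma^{g,b})-f(\sigma)\big),\qquad \gamma_g(b\,|\,\sigma)\propto e^{-[H(\sigma^{g,b})-H(\sigma)]},
\end{equation}
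where $\gamma_g(\cdot\,|\,\sigma)$ is a probability vector. A probability measure is \emph{Gibbs} if $\gamma_g$ is its conditional law of $\sigma_g$ given the other spins, for each $g$. Every Gibbs measure is reversible for \eqref{eq:glauber}, and hence stationary.

In 1971, Holley \cite{Hol} proved a converse on $\Z^d$. Every shift-invariant stationary measure is Gibbs, and the dynamics approaches the set of Gibbs measures from every shift-invariant initial law. (He treated two-valued spins; see \cite{Kun,JK19} for extensions.) This is a form of the second law of thermodynamics: a homogeneous system in contact with one heat bath cannot sustain a current. The proof shows that the free energy per site decreases, and it uses the fact that large boxes have negligible boundary.

On a nonamenable group the boundary is never negligible. Nevertheless, Shriver \cite{Shr} extended both statements, for nearest-neighbor interactions, to a class of groups containing the free groups as well as the amenable ones. His free energy is defined through finite approximations of the group and of the measure. Whether any hypothesis on the group is needed has, to our knowledge, remained open. The absence of finite approximations only defeats the proof. Moreover, one cannot build a counterexample by feeding in energy from infinity, because a shift-invariant flow delivers no net energy to a site.

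We show that a hypothesis on the group is needed.

\subsection{Main results}

\begin{conventions}
We write $\nu(f)=\int f\,\dd\nu$, and $\Ent$ denotes Shannon entropy. A law on $\A^\Gamma$ is a \emph{factor of i.i.d.} if it is the image of an i.i.d.\ family indexed by $\Gamma$ under a measurable map commuting with the shifts.
\end{conventions}

\begin{definition}
A countable group has the \emph{Holley property} if, for every finite alphabet and every interaction, each shift-invariant stationary measure of \eqref{eq:glauber} is Gibbs.
\end{definition}

\begin{theorem}\label{th:main}
There is a word-hyperbolic group $G$ such that no countable group containing $G$ has the Holley property.
\end{theorem}

We deduce this from a general criterion, whose hypothesis is that i.i.d.\ noise on the group can be stored with less entropy per site than it has.

\begin{definition}\label{def:comp}
A countable group $\Gamma$ is \emph{compressible} if there are a finite set $\X$ and a measurable map $\alpha:\X^\Gamma\to\N$ with the following property. When $X=(X_g)_{g\in\Gamma}$ is i.i.d.\ uniform on $\X$, the family $(\alpha_g(X))_{g\in\Gamma}$ determines $X$ almost surely, and
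\[
\Ent(\alpha(X))<\log|\X|.
\]
Equivalently, this Bernoulli shift has Rokhlin entropy less than $\log|\X|$.
\end{definition}

A compressible group is nonamenable, because on an amenable group the entropy of a generator is at least the Kolmogorov--Sinai entropy \cite{OW}. A countable group containing a compressible subgroup is compressible, as one sees by applying $\alpha$ on each coset.

\begin{theorem}\label{th:criterion}
Let $\Gamma$ be compressible. Then there are a finite alphabet, an interaction, a shift-invariant initial law, a local function $J$, and $c>0$ such that the Glauber dynamics $(\tau_t)_{t\ge0}$ has the following properties.
\begin{enumerate}[(i)]
\item $\mu(J)=0$ for every Gibbs measure $\mu$, shift-invariant or not.
\item $\E[J(\tau_t)]\ge c$ for every $t\ge0$.
\item The law of $\tau_t$ does not converge as $t\to\infty$.
\end{enumerate}
In particular, no limit point of these laws is Gibbs, and $\Gamma$ does not have the Holley property.
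\end{theorem}

\begin{proposition}\label{pr:group}
There is a compressible word-hyperbolic group.
\end{proposition}

Theorem \ref{th:main} is immediate from these two statements. Our contribution is Theorem \ref{th:criterion}. The idea behind Proposition \ref{pr:group} is not ours. It comes from OpenAI's counterexample to Kaplansky's direct finiteness conjecture \cite{OAI}, which combines random lines in a finite affine space, low-degree polynomials, and a complex of finite groups. As we quote that preprint from memory, we give a complete proof of the version we need and use no statement from it.

Seward \cite{Sew} showed that if every uniform Bernoulli shift over a countably infinite group has Rokhlin entropy equal to its base entropy, then the group satisfies the conjectures of Gottschalk and Kaplansky. Theorem \ref{th:criterion} therefore has the following consequence.

\begin{corollary}
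Let $\Gamma$ be a countably infinite group with the Holley property. Then every injective cellular automaton over $\Gamma$ with a finite alphabet is surjective, and $ab=1$ implies $ba=1$ in the group algebra of $\Gamma$ over any field.
\end{corollary}

\begin{remark}
On the hyperbolic group $G*\Z$, the non-Gibbs stationary measure can be chosen ergodic under shifts. Place independent copies of the example for $G$ on the cosets of $G$. Ergodicity follows because any two finite sets of cosets can be made disjoint by shifting one of them.
\end{remark}

\subsection{The role of the local equation}

Our method has a parallel in the work of Lacker and Zhang \cite{LZ} on interacting diffusions on the $D$-regular tree. Their idea is that, when the law is homogeneous, the influence of the rest of the graph on one edge can be expressed through the law of that same edge. The infinite system then reduces to a closed \emph{local equation}, which is nonlinear in the law, and solutions of this equation yield solutions of the infinite system.

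They close the equation by the Markov random field property, which is generally lost out of equilibrium. We close ours approximately, but at all times, by using the gap between the degree $D$ and the edge $2\sqrt{D-1}$ of the $\ell_2$ spectrum of the tree. The same gap gives the regime with two Gaussian solutions in \cite[Section 5]{LZ}. The law at any finite time is a factor of i.i.d., so its fluctuations see only the $\ell_2$ spectrum. An average over the neighbors of a vertex is therefore within $O(D^{-1/2})$ of its mean, uniformly in time.

We couple two layers of spins. The first is a \emph{medium}. If its interaction is changed periodically from outside, it compresses its own thermal noise and delivers work. The second is a \emph{clock}, whose local averages select the interaction of the medium. The two layers together form an autonomous reversible system. In the local equation, the mean of the clock is a deterministic point of $\R^2$, which the medium pushes around a circle forever.

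\subsection{On the scope of the results}

Our interactions are many-body, and the alphabets are large. We do not treat pair interactions or two-valued spins. We also do not decide whether every sofic group has the Holley property, or whether every interaction on every group admits a shift-invariant Gibbs measure.

\subsection{Related literature}

\subsubsection{Stationary measures}
For measures that need not be shift-invariant, Holley and Stroock \cite{HS} proved that stationarity implies the Gibbs property on $\Z$ and $\Z^2$. See \cite[Chapter IV]{Lig} for background and \cite{JKo} for a recent extension. Lammers and Toninelli \cite{LT} found a non-reversible stationary measure for an Ising model on a tree, with non-uniform couplings that single out a direction. In our example both the interaction and the measure are invariant. Rotating states of lattice systems were constructed in \cite{JK14}, for dynamics that are not reversible.

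\subsubsection{Local equations}
An exact, path-dependent local equation for the dynamics on trees was derived in \cite{LRW}. Hu and Ramanan \cite{HR} proved an H-theorem for its Markovian counterpart. The spectral bound for factors of i.i.d.\ that we use is standard; see \cite{LN,BSV}.

\subsubsection{Information and work}
The cycle of Section \ref{se:cycle} is a version of Szilard's engine \cite{Szi}. The usual reason that such an engine gains nothing is that erasing the record of a measurement costs as much as the measurement yields \cite{Ben}. On a compressible group, the record has less entropy per site than the system that it describes.

\subsection{Organization of the paper}

Section \ref{se:cycle} builds the cycle of the medium. Section \ref{se:local} adds the clock, derives the local equation, and shows that its solutions rotate. Section \ref{se:glauber} passes to Glauber dynamics and proves Theorem \ref{th:criterion}. Section \ref{se:group}, which can be read independently, proves Proposition \ref{pr:group}.

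\section{From compression to a cycle}\label{se:cycle}

The medium has configurations $\omega=(x,y)\in\X^\Gamma\times\Y^\Gamma$, where $\X$ and $\Y$ are finite. A \emph{stroke} consists of an interaction $h$ and a choice of one of the fields $x,y$, called \emph{active}. We require that, for the Hamiltonian $\sum_g h_g$, the conditional law of an active coordinate given all other coordinates depends only on the inactive field.

Let $R_g$ be the operator that resamples the active coordinate at $g$ from this law. The $R_g$ are commuting projections, and $R_gf=f$ if $f$ does not depend on that coordinate. Hence the operators
\[
R:=\prod_gR_g,\qquad \mathcal D:=\sum_g(R_g-I)
\]
map local functions to local functions. Expand $f=\prod_g(R_g+(I-R_g))f$, and collect the terms with $j$ factors of the form $I-R_g$. This gives a finite decomposition
\begin{equation}\label{eq:eigen}
f=\sum_{j\ge0}f^{(j)},\qquad f^{(0)}=Rf,\qquad \mathcal Df^{(j)}=-jf^{(j)}.
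\end{equation}

\begin{definition}\label{def:cycle}
A \emph{cycle} is a sequence of $N\ge3$ strokes $(h^k,R^k,\mathcal D^k)$, $k=1,\ldots,N$, with indices read modulo $N$, satisfying the following conditions.
\begin{enumerate}[(a)]
\item There is an i.i.d.\ law $\lambda$ such that $R^{N-1}R^Nf=\lambda(f)$ for every local $f$.
\item The numbers $w_k:=\lambda\big(R^1\cdots R^k(h^{k+1}-h^k)\big)$ satisfy $\sum_{k=1}^Nw_k<0$.
\end{enumerate}
\end{definition}

Here $w_k$ is the work per site needed to switch from $h^k$ to $h^{k+1}$ after the $k$th stroke.

\begin{proposition}\label{pr:cycle}
Every compressible group admits a cycle.
\end{proposition}

\begin{proof}
Let $\X$, $X$, and $\alpha$ be as in Definition \ref{def:comp}. Choose $\delta>0$ and then $\epsilon\in(0,1)$ such that
\begin{equation}\label{eq:eps}
\Ent(\alpha(X))<\log|\X|-3\delta,\qquad -\log(1-\epsilon)+3\epsilon\log(|\X|/\epsilon)<\delta.
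\end{equation}

We first make the encoding and the decoding local. By martingale convergence, there are $k\in\N$, a nonempty finite set $W\subset\Gamma$, and a function $B$ of the coordinates in $W$, such that $B\big((\alpha_g(X)\wedge k)_g\big)=X_o$ with probability at least $1-\epsilon$. Truncation does not increase entropy, and entropy is continuous for laws on a fixed finite set. Approximating $\alpha\wedge k$ in probability by a local function $A$, we therefore obtain
\begin{equation}\label{eq:code}
\Ent(A(X))<\log|\X|-3\delta,\qquad \PP\big(B((A_g(X))_g)\ne X_o\big)\le2\epsilon.
\end{equation}
Let $\Y$ be the range of $A$ and $\pi$ the law of $A(X)$. Since $A$ is local, $\pi$ is strictly positive on $\Y$.

For $u\in[0,1)$, define probability kernels on $\Y$ and on $\X$, respectively, by
\[
p_u(b\,|\,z)=(1-u)\pi(b)+u1_{\{b=z\}},\qquad r_u(b\,|\,z)=\frac{1-u}{|\X|}+u1_{\{b=z\}}.
\]
Consider the following two families of strokes:
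\begin{align*}
\mathsf Y_u:&\quad h=\log|\X|-\log p_u(y_o\,|\,A(x)), && y\text{ active},\\
\mathsf X_u:&\quad h=-\log\pi(y_o)-\log r_u(x_o\,|\,B(y)), && x\text{ active}.
\end{align*}
The first resamples each $y_g$ from $p_u(\cdot\,|\,A_g(x))$. The second resamples each $x_g$ from $r_u(\cdot\,|\,B_g(y))$. Set $u_1=1-\epsilon/|W|$ and $u_2=1-\epsilon$. For a large integer $n$, take the $N=2n+2$ strokes
\[
\mathsf Y_{u_1/n},\ \mathsf Y_{2u_1/n},\ \ldots,\ \mathsf Y_{u_1},\quad
\mathsf X_{u_2},\ \mathsf X_{(n-1)u_2/n},\ \ldots,\ \mathsf X_0,\quad \mathsf Y_0.
\]
Condition (a) holds with $\lambda=(\mathrm{Unif}(\X)\otimes\pi)^\Gamma$.

To check (b), consider first a switch from $\mathsf Y_u$ to $\mathsf Y_{u'}$. Its work is an average over $z$ of the relative entropy
\[
\sum_bp_u(b\,|\,z)\log\frac{p_u(b\,|\,z)}{p_{u'}(b\,|\,z)}
\le\sum_b\frac{(p_u(b\,|\,z)-p_{u'}(b\,|\,z))^2}{p_{u'}(b\,|\,z)}\le\frac C{n^2}.
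\]
The constant $C$ does not depend on $n$, because the kernels are bounded below for $u'\le u_1$. The same bound holds for a switch from $\mathsf X_u$ to $\mathsf X_{u'}$. There are $2n$ switches of these two kinds. The switch from $\mathsf X_0$ to $\mathsf Y_0$ has zero work, since the two interactions agree.

It remains to treat the switch from $\mathsf Y_{u_1}$ to $\mathsf X_{u_2}$. At that moment $x$ is still i.i.d.\ uniform, and $y_o$ has law $\pi$. With probability at least $1-\epsilon$, we have $y_g=A_g(x)$ for all $g\in W$. By \eqref{eq:code}, $x_o\ne B(y)$ with probability at most $3\epsilon$. The old interaction is at least $\log|\X|$ pointwise, so
\[
w_n\le\Ent(\pi)-\log(1-\epsilon)+3\epsilon\log(|\X|/\epsilon)-\log|\X|<-2\delta,
\]
by \eqref{eq:eps} and \eqref{eq:code}. Thus $\sum_kw_k\le-2\delta+2C/n$, which is negative for large $n$.
\end{proof}

\section{From the cycle to the local equation}\label{se:local}

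In this section $\Gamma$ is a nonamenable group with a fixed cycle, and
\[
a:=-\frac1{2\pi}\sum_{k=1}^Nw_k>0.
\]
We begin with the estimate that will close the local equation.

\begin{lemma}\label{le:average}
For each $\rho\in(0,1)$, there is a finitely supported symmetric probability measure $\kappa$ on $\Gamma$, with $\kappa(o)=0$ and $\sum_g\kappa(g)^2\le\rho^2$, such that
\begin{equation}\label{eq:average}
\Big\|\sum_g\kappa(g)f_g-\nu(f)\Big\|_{L^2(\nu)}\le\rho\|f\|_\infty
\end{equation}
for every factor of i.i.d.\ $\nu$ and every bounded measurable $f$.
\end{lemma}

\begin{proof}
We first choose $\kappa$ so that convolution by $\kappa$ has norm at most $\rho$ on $\ell_2(\Gamma)$. If $\Gamma$ contains a nonabelian free group, take the uniform measure on the $D$ neighbors of $o$ in the Cayley tree of a free subgroup of large rank. The norm is then $2\sqrt{D-1}/D$. In general, Kesten's criterion \cite{Kes} gives a finitely supported symmetric probability measure of norm less than one. A high convolution power has norm at most $\rho/3$, and hence mass at most $\rho/3$ at $o$. Removing this mass and normalizing gives the required $\kappa$. Applying the operator to $1_{\{o\}}$ shows that $\sum_g\kappa(g)^2\le\rho^2$.

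The $L^2$ space of an i.i.d.\ family has an orthonormal basis of finite products of functions of single coordinates, which $\Gamma$ permutes. The stabilizer $F$ of a nonconstant basis element preserves a nonempty finite subset of $\Gamma$, and so is finite. The orbit of this element spans a copy of $\ell_2(\Gamma/F)$, which is a subrepresentation of $\ell_2(\Gamma)$. Hence $f\mapsto\sum_g\kappa(g)f_g$ has norm at most $\rho$ on functions of mean zero. This proves \eqref{eq:average}.
\end{proof}

\subsection{The coupled system}

Divide $\R/2\pi\Z$ into the consecutive arcs
\[
I_k=\Big[\frac{(2k-2)\pi}N,\frac{(2k-1)\pi}N\Big],\qquad I_k'=\Big[\frac{(2k-1)\pi}N,\frac{2k\pi}N\Big],\qquad k=1,\ldots,N.
\]
The $k$th stroke will take place on $I_k$, and the next switch on $I_k'$. Choose a smooth partition of unity $(\varphi_k)$ with $\varphi_k=1$ on $I_k$ and $\varphi_k=0$ off $I_{k-1}'\cup I_k\cup I_k'$. Choose smooth functions $\chi_k\ge0$ that vanish off $I_k$ and equal $1$ on the middle half of $I_k$. Let $P$ be a primitive of
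\begin{equation}\label{eq:P}
P'=-a-\sum_kw_k\,\varphi_{k+1}'1_{I_k'}.
\end{equation}
The right-hand side is smooth and has integral zero, so $P$ is a smooth function on the circle.

Let $\Ann=\{m\in\R^2:1/4\le|m|\le3/4\}$. We view $\varphi_k$, $\chi_k$, and $P$ as functions of the polar angle $\theta$ of $m=(m^1,m^2)\in\Ann$, and set
\[
V_0(m)=(|m|-\tfrac12)^2+P(\theta),\qquad V(m)=V_0(m)-\sum_{j=1}^2\int_0^{m^j}\artanh z\,\dd z.
\]
Extend $V$, $\varphi_k$, and $\chi_k$ smoothly from $\Ann$ to $\R^2$, keeping $\chi_k\ge0$.

Add a clock spin $s_g\in\{-1,1\}^2$ at every site. Thus $\sigma=(s,\omega)$ has alphabet $\A_0=\{-1,1\}^2\times\X\times\Y$. Given $\rho$, take $\kappa$ from Lemma \ref{le:average}, and define
\begin{equation}\label{eq:H}
\begin{gathered}
m_g=\sum_{u\in\Gamma}\kappa(u)s_{gu},\qquad U(m,\omega)=V(m)+\sum_k\varphi_k(m)h^k(\omega),\\
H(\sigma)=\sum_gU(m_g,g^{-1}\omega).
\end{gathered}
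\end{equation}
Let $\beta_g^j$ be half the change in $H$ when $s_g^j$ is changed from $-1$ to $1$. For $\mu\in[-1,1]$, let $\hat\mu$ be the nearest point of $[-3/4,3/4]$, and put
\[
\Theta(\mu,\beta)=\frac1{2\sqrt{1-\hat\mu^2}}\,\frac{z}{\sinh z},\qquad z=\beta+\artanh\hat\mu,
\]
where $z/\sinh z=1$ at $z=0$. This function is positive and locally Lipschitz. The addition formula for $\sinh$ gives
\begin{equation}\label{eq:Theta}
2\Theta(\mu,\beta)(\mu\cosh\beta+\sinh\beta)=\beta+\artanh\mu,\qquad|\mu|\le3/4.
\end{equation}

For $\Lambda>0$, define a generator $L=\sum_gL_g$, where $L_g$ consists of the following moves.
\begin{enumerate}
\item For $j=1,2$, flip $s_g^j$ at rate $\Theta(m_g^j,\beta_g^j)\exp(s_g^j\beta_g^j)$.
\item For each $k$, at rate $\Lambda\chi_k(m_g)$, resample the coordinate at $g$ that is active in stroke $k$, using its conditional law for $H$.
\item At rate $\rho$, resample all of $\sigma_g$, using its conditional law for $H$.
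\end{enumerate}
Note that $m_g$ does not depend on $\sigma_g$, because $\kappa(o)=0$, and that $\beta_g^j$ does not depend on $s_g^j$. Hence each move satisfies detailed balance for $H$. The rates are shift-invariant and of finite range. By (3), every change of a single spin has positive rate.

\subsection{Derivation of the local equation}

Write $m^\perp=(-m^2,m^1)$, and define the local function $F:=m_o^\perp\cdot s_o$.

\begin{proposition}\label{pr:closure}
Let $\nu$ be a factor of i.i.d.\ on $\A_0^\Gamma$ with $m:=\nu(s_o)\in\Ann$. Let $f$ be a local function of $\omega$. Then
\begin{align}
\nu(Ls_o)&=-\nabla V_0(m)-\sum_k\nu(h^k)\nabla\varphi_k(m)+O(\rho),\label{eq:cl1}\\
\nu(Lf)&=\Lambda\sum_k\chi_k(m)\,\nu(\mathcal D^kf)+O(\rho),\label{eq:cl2}\\
\nu(L_oF)&=m^\perp\cdot\nu(Ls_o)+O(\rho).\label{eq:cl3}
\end{align}
The implied constants may depend on $\Lambda$, $f$, and the fixed functions above, but not on $\rho$, $\kappa$, or $\nu$.
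\end{proposition}

\begin{proof}
By Lemma \ref{le:average} and shift invariance, $\nu(|m_g-m|)\le2\rho$ for every $g$. Changing $s_o^j$ from $-1$ to $1$ increases $m_g^j$ by $2\kappa(g^{-1})=2\kappa(g)$. Taylor's formula therefore gives
\[
\beta_o^j=\sum_g\kappa(g)\,\partial_jU(m_g,g^{-1}\omega)+O\Big(\sum_g\kappa(g)^2\Big).
\]
In particular, $\beta_o^j$ is bounded uniformly in $\kappa$. Replace each $m_g$ by $m$, and then apply \eqref{eq:average} to each $h^k$. We find that $\nu(|\beta_o^j-\bar\beta^j|)=O(\rho)$, where
\[
\bar\beta^j:=\partial_jV(m)+\sum_k\nu(h^k)\,\partial_j\varphi_k(m).
\]
The moves (1) and (3) give
\[
Ls_o^j=-2\Theta(m_o^j,\beta_o^j)\big(s_o^j\cosh\beta_o^j+\sinh\beta_o^j\big)+O(\rho).
\]
Replace $(m_o^j,\beta_o^j)$ by $(m^j,\bar\beta^j)$, take expectations, and use \eqref{eq:Theta}. This yields
\[
\nu(Ls_o^j)=-\bar\beta^j-\artanh m^j+O(\rho),
\]
which is \eqref{eq:cl1}. Next, $L_oF=m_o^\perp\cdot Ls_o$, and $Ls_o$ is bounded uniformly in $\kappa$. This gives \eqref{eq:cl3}.

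The rates of the moves (2) that affect $f$ are Lipschitz functions of the variables $m_g$, for $g$ in a finite set that does not depend on $\kappa$. Replacing all of these variables by $m$ costs $O(\rho)$. If $\chi_k(m)>0$, then $U(m,\cdot)=V(m)+h^k$, so after this replacement the resampling is that of the $k$th stroke. The moves (1) do not affect $f$, and the moves (3) contribute $O(\rho)$. This proves \eqref{eq:cl2}.
\end{proof}

\begin{definition}\label{def:local}
Let $\F$ be a finite set of local functions of $\omega$. Let $(\nu_t)_{t\ge0}$ be laws on $\A_0^\Gamma$ such that $t\mapsto\nu_t(f)$ is $C^1$ for each local $f$, and set $m(t)=\nu_t(s_o)$. We say that $(\nu_t)$ \emph{solves the local equation on $\F$ up to error $\eta$} if, whenever $m(t)\in\Ann$,
\begin{align}
\Big|\dot m+\nabla V_0(m)+\sum_k\nu_t(h^k)\nabla\varphi_k(m)\Big|&\le\eta,\label{eq:loc1}\\
\Big|\frac{\dd}{\dd t}\nu_t(f)-\Lambda\sum_k\chi_k(m)\,\nu_t(\mathcal D^kf)\Big|&\le\eta,\qquad f\in\F.\label{eq:loc2}
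\end{align}
\end{definition}

\subsection{Rotation in the local equation}

The errors in Definition \ref{def:local} do not accumulate, because the last two strokes reset the medium in every turn.

\begin{proposition}\label{pr:rotation}
There are $\F$, $\Lambda>0$, and $\eta\in(0,a/8)$ with the following property. Suppose $(\nu_t)$ solves the local equation on $\F$ up to error $\eta$, that $m(0)=(1/2,0)$, and that $\omega$ has law $\lambda$ under $\nu_0$. Then, for all $t\ge0$,
\begin{equation}\label{eq:boot}
m(t)\in\Ann,\qquad a/2\le m(t)^\perp\cdot\dot m(t)\le2a.
\end{equation}
\end{proposition}

\begin{proof}
Put $d^k=h^{k+1}-h^k$. Let $\F_0$ consist of the functions $R^{k-i+1}\cdots R^kd^k$, for $1\le k\le N$ and $0\le i\le N+2$, where the product is empty if $i=0$. Let $\F$ consist of all components \eqref{eq:eigen} of the members of $\F_0$, with respect to each of the $N$ strokes. Below, $C$ does not depend on $\Lambda$ or $\eta$. We assume that $\eta<\min(a/8,1/4)$.

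Let $\theta(t)$ be the continuous polar angle of $m(t)$, with $\theta(0)=0$, so that $m^\perp\cdot\dot m=|m|^2\dot\theta$. We have $\varphi_k+\varphi_{k+1}=1$ on $I_k'$. Hence, while $m\in\Ann$, equations \eqref{eq:P} and \eqref{eq:loc1} give
\begin{gather}
\Big|\frac{\dd}{\dd t}|m|+2\big(|m|-\tfrac12\big)\Big|\le\eta,\label{eq:radial}\\
\Big||m|^2\dot\theta-a+\sum_k1_{I_k'}(\theta)\,\varphi_{k+1}'(\theta)\big(\nu_t(d^k)-w_k\big)\Big|\le\eta.\label{eq:angular}
\end{gather}
Let $T$ be the supremum of the times up to which \eqref{eq:boot} holds. The sum in \eqref{eq:angular} vanishes at $t=0$, so $T>0$. Suppose that $T<\infty$. On $[0,T]$ we have $a/2\le\dot\theta\le32a$, and \eqref{eq:radial} gives $\big||m|-1/2\big|\le\eta/2$.

Let $T_n\le T$ be a time at which $\theta=2\pi n/N$, and let $k\equiv n+1$ modulo $N$. Suppose $t\le T$ belongs to the passage of $\theta$ through $I_k'$ that follows $T_n$. On $[T_n,t]$, the function $\chi_k$ is the only one of $\chi_1,\ldots,\chi_N$ that can be nonzero. The bounds on $\dot\theta$ give
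\[
t-T_n\le\frac{4\pi}{Na},\qquad\int_{T_n}^t\chi_k(m(r))\,\dd r\ge\frac\pi{64Na}.
\]
Decompose $f\in\F_0$ as in \eqref{eq:eigen}, with respect to stroke $k$. By \eqref{eq:loc2},
\[
\Big|\frac{\dd}{\dd r}\nu_r(f^{(j)})+j\Lambda\chi_k(m(r))\,\nu_r(f^{(j)})\Big|\le\eta,\qquad r\in[T_n,t].
\]
Integrating these inequalities and summing over $j$, we get
\begin{equation}\label{eq:stroke}
\big|\nu_t(f)-\nu_{T_n}(R^kf)\big|\le\epsilon_1:=C\big(e^{-\pi\Lambda/(64Na)}+\eta\big).
\end{equation}
This applies in particular when $t=T_{n+1}$.

Apply \eqref{eq:stroke} $k$ times, starting with $f=d^k$ and going back to the beginning $t_0$ of the current turn. It follows that $\nu_t(d^k)$ is within $k\epsilon_1$ of $\nu_{t_0}(R^1\cdots R^kd^k)$. If $t_0=0$, the latter equals $w_k$. Otherwise, apply \eqref{eq:stroke} twice more and use Definition \ref{def:cycle}(a). In both cases,
\[
|\nu_t(d^k)-w_k|\le(N+2)\epsilon_1\qquad\text{whenever }t\le T\text{ and }\theta(t)\in I_k'.
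\]
Choose $\Lambda$ large and $\eta$ small so that $(N+2)\epsilon_1\max_k\|\varphi_k'\|_\infty\le a/8$. Then \eqref{eq:angular} gives $|m^\perp\cdot\dot m-a|\le a/4$ on $[0,T]$. As $m(T)$ lies in the interior of $\Ann$, continuity shows that \eqref{eq:boot} persists beyond $T$. This is a contradiction.
\end{proof}

\section{From the local equation to Glauber dynamics}\label{se:glauber}

The rates of $L$ are reversible, but they are not of the form \eqref{eq:glauber}. We now imitate them by Glauber dynamics. Each spin is stored at two different sites, and the rates are encoded in the energy of a disagreement between the copies.

\subsection{Two copies of each spin}

Write $c_g(\sigma,b)>0$ for the rate of $\sigma\to\sigma^{g,b}$ under $L$, where $b\ne\sigma_g$. For $b\ne b'$, set
\[
K_g(\sigma;b,b')=\sqrt{c_g(\sigma^{g,b},b')\,c_g(\sigma^{g,b'},b)}.
\]
This is symmetric in $(b,b')$ and does not depend on $\sigma_g$. Detailed balance reads
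\begin{equation}\label{eq:db}
c_g(\sigma,b)=K_g(\sigma;\sigma_g,b)\,e^{-[H(\sigma^{g,b})-H(\sigma)]/2}.
\end{equation}

Fix $u\in\Gamma\setminus\{o\}$, and let $\A=\A_0^2$. Identify a pair $(\sigma^0,\sigma^1)$ of configurations in $\A_0^\Gamma$ with $\tau\in\A^\Gamma$, through $\tau_g=(\sigma_g^0,\sigma_{gu}^1)$. This identification commutes with the shifts. Call a position $g$ a \emph{defect} if $\sigma_g^0\ne\sigma_g^1$. For $M\ge1$, define
\begin{equation}\label{eq:Htilde}
\widetilde H(\tau)=\frac{H(\sigma^0)+H(\sigma^1)}2+\sum_{g:\,\sigma_g^0\ne\sigma_g^1}\Big(M-\frac12\sum_{i=0}^1\log K_g(\sigma^i;\sigma_g^0,\sigma_g^1)\Big).
\end{equation}
This is the Hamiltonian of an interaction on $\A^\Gamma$. Let $\mathcal L$ be its Glauber generator, and let $(\tau_t)$ be the process started from $\sigma^0=\sigma^1$ with a given i.i.d.\ law.

Let $(\xi_g)$ be independent fair bits, and set $\sigma^\xi=(\sigma_g^{\xi_g})_g$. For a local function $f$ on $\A_0^\Gamma$, define
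\[
\widetilde f(\tau)=\E_\xi[f(\sigma^\xi)],\qquad\nu_t(f)=\E\big[\widetilde f(\tau_{e^Mt})\big].
\]
The process can be constructed from independent Poisson clocks and uniform marks at the sites. Since the range is finite, each spin at a given time depends on almost surely finitely many of these and of the initial spins. Hence $\nu_t$ is a factor of i.i.d.\ for each $t$. Also, $t\mapsto\nu_t(f)$ is $C^1$, with derivative $e^M\E[\mathcal L\widetilde f(\tau_{e^Mt})]$.

Finally, let $Q^i$ resample the single coordinate $\sigma_o^i$ from its conditional law for $\widetilde H$, and define the local function
\begin{equation}\label{eq:J}
J^f=e^M(Q^0+Q^1-2I)\widetilde f.
\end{equation}
Every Gibbs measure for $\widetilde H$ is invariant under $Q^0$ and $Q^1$, and so gives $J^f$ mean zero.

\begin{lemma}\label{le:imitate}
For each local $f$ there is a constant $C_f$, independent of $M$ and $t$, such that
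\[
\Big|\frac{\dd}{\dd t}\nu_t(f)-\nu_t(Lf)\Big|\le C_fe^{-M},\qquad\big|\E[J^f(\tau_{e^Mt})]-\nu_t(L_of)\big|\le C_fe^{-M}.
\]
\end{lemma}

\begin{proof}
All constants in this proof are independent of $M$ and of time. An update of one site resamples one copy at each of two different positions. Apart from the term $M$, the energy changes in \eqref{eq:Htilde} are bounded. So, in any configuration, the update leaves $i$ given positions among these two defective with probability $O(e^{-iM})$.

Let $p_S(t)$ be the probability that every position in $S$ is a defect of $\tau_t$. Each position has its copies at two sites, and $p_S(0)=0$. For $|S|=1$, the preceding bound gives $\dot p_S\le-2p_S+Ce^{-M}$, and so $p_S=O(e^{-M})$. For $|S|=2$, it then gives $\dot p_S\le-2p_S+Ce^{-2M}$, and so $p_S=O(e^{-2M})$.

Fix a finite set $W$ containing all positions on which $f$ and $Lf$ depend. Enlarge it to contain all positions involved in any update that can affect $\widetilde f$, or in any term of \eqref{eq:Htilde} that such an update can change. There are three cases.

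Suppose $W$ contains no defect, and write $\sigma$ for the common configuration there. By \eqref{eq:db}, changing either copy at $g$ to $b\ne\sigma_g$ multiplies $e^{-\widetilde H}$ by $e^{-M}c_g(\sigma,b)$. This change therefore has rate $e^{-M}c_g(\sigma,b)+O(e^{-2M})$. It changes $\widetilde f$ by $\frac12(f(\sigma^{g,b})-f(\sigma))$. Updates that change two coordinates have rate $O(e^{-2M})$. Summing over the two copies, we get
\[
\mathcal L\widetilde f(\tau)=e^{-M}Lf(\sigma)+O(e^{-2M}).
\]

Suppose $W$ contains exactly one defect $g$. This event has probability $O(e^{-M})$. Each copy at $g$ is changed to agree with the other at rate $1-O(e^{-M})$. The resulting changes of $\widetilde f$ are $\pm\frac12(f(\sigma^1)-f(\sigma^0))$, and they cancel. All other changes have rate $O(e^{-M})$. Hence $\mathcal L\widetilde f=O(e^{-M})$ in this case.

Lastly, $W$ contains two or more defects with probability $O(e^{-2M})$, and $\mathcal L\widetilde f$ is always $O(1)$. Taking expectations and multiplying by $e^M$ proves the first bound. The same three cases prove the second, with $Q^0+Q^1-2I$ in place of $\mathcal L$ and $L_o$ in place of $L$.
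\end{proof}

\subsection{Proof of Theorem \ref{th:criterion}}

The group is nonamenable, and it has a cycle by Proposition \ref{pr:cycle}. Choose $\F$, $\Lambda$, and $\eta$ by Proposition \ref{pr:rotation}. Next choose $\rho$ so that the errors in Proposition \ref{pr:closure} are at most $\eta/2$ for all $f\in\F$. This fixes $H$ and $L$. Finally, choose $M$ so that the errors in Lemma \ref{le:imitate} are at most $\eta/2$ for the vector $s_o$, for $F$, and for all $f\in\F$.

Start the dynamics from $\sigma^0=\sigma^1=(s,\omega)$, where $\omega$ has law $\lambda$ and $s$ is an independent i.i.d.\ field of mean $(1/2,0)$. By Proposition \ref{pr:closure} and Lemma \ref{le:imitate}, $(\nu_t)$ solves the local equation on $\F$ up to error $\eta$. Hence \eqref{eq:boot} holds for all $t$.

Take $J=J^F$ from \eqref{eq:J}, so that (i) holds. By Lemma \ref{le:imitate}, \eqref{eq:cl3}, and \eqref{eq:boot},
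\[
\E[J(\tau_{e^Mt})]\ge m(t)^\perp\cdot\dot m(t)-\tfrac32\eta\ge a/4,\qquad t\ge0.
\]
This proves (ii). The vector $m(t)$ is the mean of a local function of $\tau_{e^Mt}$, and it winds around $\Ann$ infinitely often. This proves (iii).

The process is Feller and its state space is compact. So the time averages $T^{-1}\int_0^T\mathrm{Law}(\tau_t)\,\dd t$ have a limit point as $T\to\infty$, and any such limit is stationary \cite[Chapter I]{Lig}. It is shift-invariant and gives $J$ mean at least $a/4$. By (i), it is not Gibbs. \hfill\qedsymbol

\section{A compressible hyperbolic group}\label{se:group}

This section proves Proposition \ref{pr:group}, following the idea of \cite{OAI}. Let $d=37$, let $q$ be a sufficiently large power of two, and let $\mathbb K$ be the field with $q$ elements. The number of lines through a point of $\mathbb K^d$ is
\[
t:=\frac{q^d-1}{q-1}\in[q^{d-1},2q^{d-1}].
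\]
For a finite subgroup $E$ of a group $G$, write $\widehat E=\sum_{g\in E}g\in\mathbb K[G]$.

\begin{lemma}\label{le:identity}
There are a word-hyperbolic group $G$, an integer $n\le q^{d+3}$, finite subgroups $G_1,\ldots,G_n$ of $G$, and vectors $v_1,\ldots,v_n\in\mathbb K^t$, such that
\begin{equation}\label{eq:identity}
\sum_{i=1}^nv_iv_i^\top\,\widehat G_i=\mathrm{Id}\quad\text{in }M_t(\mathbb K[G]),\qquad\sum_{i=1}^n\frac1{|G_i|}\le\frac{4t}q.
\end{equation}
\end{lemma}

We first show how the lemma gives compression.

\subsection{Proof of Proposition \ref{pr:group}}

Let $\X=\mathbb K^t\times\{1,\ldots,n\}$, and let $X_g=(z_g,r_g)$ be i.i.d.\ uniform. The symbol
\[
y_i(g):=\sum_{h\in G_i}v_i^\top z_{gh}\in\mathbb K
\]
depends on $g$ only through the coset $gG_i$. By \eqref{eq:identity}, we have $z_g=\sum_iv_i\,y_i(g)$.

Let $\mathcal I(g)$ be the set of indices $i$ such that $r_g$ is the minimum of $r$ on $gG_i$. Let $\alpha_g(X)$ consist of $r_g$ and the word that lists $y_i(g)$ for $i\in\mathcal I(g)$, in increasing order of $i$. The family $(\alpha_g(X))_g$ determines $r$, and hence the sets $\mathcal I(g)$. Every coset contains a minimizer, so the family also determines all the $y_i(g)$, and therefore $X$.

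It remains to bound the entropy. We have
\[
\PP(i\in\mathcal I(o))=\frac1n\sum_{j=1}^n(j/n)^{|G_i|-1}\le\frac1{|G_i|}+\frac1n.
\]
So the word has mean length at most $4t/q+1$. Its length takes at most $n+1$ values, and thus
\[
\Ent(\alpha(X))\le\log n+\log(n+1)+(4t/q+1)\log q<\log n+t\log q=\log|\X|
\]
for large $q$. \hfill\qedsymbol

\subsection{Proof of Lemma \ref{le:identity}}

We construct the vectors, then an incidence graph, and then the group.

\vskip.2cm
\noindent\textbf{The vectors.}
Choose $\mathbb K_0\subset\mathbb K$ with $|\mathbb K_0|=\lfloor q/(2d)\rfloor$. For large $q$, there is a set $S\subset\mathbb K_0^d$ with $|S|=t$. Products of Lagrange polynomials give polynomials $(f_s)_{s\in S}$ on $\mathbb K^d$, of total degree at most $(q-2)/2$, with $f_s(s')=1_{\{s=s'\}}$ for $s,s'\in S$. For $b\in\mathbb K^d$, set
\[
v(b)=(f_s(b))_{s\in S},\qquad C(b)=v(b)v(b)^\top.
\]
The entries of $C$ have degree at most $q-2$, and $\sum_{z\in\mathbb K}z^j=0$ for $0\le j\le q-2$. Hence $C$ sums to zero over every affine line, and therefore over $\mathbb K^d$. Moreover, $\sum_{s\in S}C(s)=\mathrm{Id}$.

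Let $\mathcal P$ be the disjoint union of $\mathbb K^d$ and a copy $\{s^*:s\in S\}$ of $S$. Put $v(s^*)=v(s)$ and $C(s^*)=C(s)$. Then $|\mathcal P|\le2q^d$, and
\begin{equation}\label{eq:total}
\sum_{p\in\mathcal P}C(p)=\mathrm{Id}.
\end{equation}

\vskip.2cm
\noindent\textbf{The incidence graph.}
Fix a prime $\ell$ with $q^4<\ell<2q^4$, and let $\mathcal N=S\times\{0,\ldots,\ell\}$. For each $x=(s,j)\in\mathcal N$, choose independently a uniform line through $s$. Join $x$ to $s^*$ and to the $q-1$ points of this line other than $s$. Write $x\sim p$ for adjacency in the resulting bipartite graph. For every outcome,
\begin{equation}\label{eq:line}
\sum_{p\sim x}C(p)=0,\qquad x\in\mathcal N.
\end{equation}

Each $s^*$ has degree $\ell+1$. The degree of $p\in\mathbb K^d$ is binomial, with $(t-1_S(p))(\ell+1)$ trials and success probability $1/t$. Its mean is within $1$ of $\ell+1$, and its variance is at most $\ell+1$. Thus $\Delta:=\sum_p|\deg p-\ell-1|$ has mean at most $2q^d\sqrt\ell$.

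Two distinct elements of $\mathcal P$ have at most $q(\ell+1)/t$ common neighbors in expectation. Indeed, $s$ and $s^*$ have none, and any other pair determines a line, which contains at most $q$ points of $S$. Distinct elements of $\mathcal N$ receive independent lines. So the expected number of cycles of length $2k$ is at most
\[
\big(|\mathcal P|\,q(\ell+1)/t\big)^k\le(4q^6)^k.
\]
The number $Z$ of cycles of length at most $12$ therefore has mean at most $2^{13}q^{36}$. Since $d=37$, we can fix an outcome with $\Delta+2Z\le3q^d\sqrt\ell$.

At each $p$ of degree greater than $\ell+1$, delete the surplus edges. Then delete an edge from each remaining cycle of length at most $12$. The resulting graph $\mathcal G$ has girth at least $14$, its degrees on $\mathcal P$ are at most $\ell+1$, and
\begin{equation}\label{eq:deleted}
\#\{\text{deleted edges}\}+\sum_p\big(\ell+1-\deg_{\mathcal G}p\big)\le\Delta+2Z\le3q^d\sqrt\ell.
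\end{equation}

\vskip.2cm
\noindent\textbf{The group.}
Let $E_x=\Z/\ell\Z$ for $x\in\mathcal N$, and $E_p=(\Z/\ell\Z)^2$ for $p\in\mathcal P$. Each $E_p$ has exactly $\ell+1$ subgroups of order $\ell$. For each edge $xp$ of $\mathcal G$, choose an embedding $E_x\to E_p$, so that different neighbors of $p$ have different images. Let $G$ be the free product of all these groups, modulo the identifications given by the embeddings.

We use the following theorem \cite[Theorem II.12.28]{BH}. Consider a simple complex of groups over a finite poset whose realization is simply connected and piecewise hyperbolic. If every local development has curvature at most $-1$, then the local groups inject into their direct limit, and the development is $\mathrm{CAT}(-1)$. In dimension two, the curvature condition says that every embedded loop in the link of a vertex has length at least $2\pi$ \cite[Chapter II.5]{BH}.

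Apply this to the cone over $\mathcal G$, with the trivial group at the apex. The cone is contractible, and the direct limit is $G$. Give each triangle the hyperbolic metric with angle $\pi/7$ at the apex, $\pi/2$ at its vertex $x\in\mathcal N$, and $\pi/3$ at its vertex $p\in\mathcal P$. The links in the local developments are as follows.
\begin{itemize}
\item At the apex, the link is $\mathcal G$, which has girth at least $14$.
\item At $x$, it is the complete bipartite graph between $E_x$ and the neighbors of $x$ in $\mathcal G$. Its girth is at least $4$.
\item At $p$, it is the incidence graph between the elements of $E_p$ and the cosets of the embedded subgroups. Two distinct cosets share at most one element, so its girth is at least $6$.
\end{itemize}
In each case every embedded loop has length at least $2\pi$. Hence all the $E_x$ and $E_p$ embed in $G$. Moreover, $G$ acts on a locally finite $\mathrm{CAT}(-1)$ complex with finite stabilizers and compact quotient, so it is word-hyperbolic.

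\vskip.2cm
\noindent\textbf{The identity.}
The subgroups $E$ of order $\ell$ in $E_p$ cover the identity $\ell+1$ times and every other element once. Since $\ell$ is odd and $\mathbb K$ has characteristic two, this gives $\sum_E\widehat E=1+\widehat E_p$. Summing over the neighbors of $p$ in the original graph, we obtain
\[
\sum_{x\sim p}\widehat E_x=1+\widehat E_p+\sum_{E\in\mathcal E_p}\widehat E.
\]
Here $\mathcal E_p$ lists the groups $E_x$ for the deleted edges $xp$, together with the subgroups of order $\ell$ in $E_p$ that were not used as images. Multiply by $C(p)$ and sum over $p$. The left-hand side vanishes by \eqref{eq:line}. Using \eqref{eq:total}, we find
\[
\mathrm{Id}=\sum_pv(p)v(p)^\top\Big(\widehat E_p+\sum_{E\in\mathcal E_p}\widehat E\Big).
\]
This is an identity of the form \eqref{eq:identity}. By \eqref{eq:deleted}, it has $n\le2q^d+3q^d\sqrt\ell\le q^{d+3}$ terms, and
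\[
\sum_{i=1}^n\frac1{|G_i|}\le\frac{2q^d}{\ell^2}+\frac{3q^d}{\sqrt\ell}\le4q^{d-2}\le\frac{4t}q.
\]
This completes the proof. \hfill\qedsymbol

\end{document}
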